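\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmCS}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calW}{\mathcal W}
\newcommand{\bn}{\mathbf n}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}
\title[Cat maps with almost maximal entropy]{Quantized cat maps whose semiclassical measures all have almost maximal entropy}
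\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum unique ergodicity for a cat map is the statement that every semiclassical measure has maximal entropy. The known bounds that hold for all eigenfunctions and all values of Planck's constant give at most half of the maximum, and in dimension two one half is sharp. We show that for every $\epsilon>0$ there is a hyperbolic symplectic automorphism of a torus all of whose semiclassical measures have at least $1-\epsilon$ times the maximal entropy. The periodic orbits then carry mass at most $\epsilon$. We use no Hecke symmetry and no randomness, and we exclude no value of Planck's constant.
\end{abstract}
\maketitle

\section{Introduction}
A hyperbolic matrix $A\in\Sp(2g,\bbZ)$ acts on $\bbT^{2g}=\bbR^{2g}/\bbZ^{2g}$ as an Anosov diffeomorphism, called a cat map. Its quantization goes back to Hannay and Berry \cite{HB}. For each integer $N\geq1$, the inverse Planck constant, it consists of a space $\calH_N$ of dimension $N^g$, observables $\Op_N(f)$ for $f\in C^\infty(\bbT^{2g})$, and a unitary propagator $U_N(A)$. A measure $\mu$ is a \emph{semiclassical measure} if, along some sequence $N\to\infty$, there are normalized eigenfunctions $\psi_N$ of $U_N(A)$ with
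\begin{equation}\label{e:limit}
\langle\Op_N(f)\psi_N,\psi_N\rangle\to\int f\,d\mu\qquad\text{for all }f\in C^\infty(\bbT^{2g}).
\end{equation}
Such a $\mu$ is an $A$-invariant probability measure. Quantum unique ergodicity, the analogue of the conjecture of Rudnick and Sarnak \cite{RS}, asks that $\mu$ always be Lebesgue measure. This is the same as asking that its Kolmogorov--Sinai entropy $h(\mu)$ equal the topological entropy $\htop(A)$.

Positive results are known after restricting the eigenfunctions or the integers $N$. Kurlberg and Rudnick \cite{KR00} proved equidistribution of Hecke eigenfunctions for $g=1$. Kelmer treated these in higher dimension \cite{Ke10}, and studied the size and fluctuations of their matrix elements modulo prime powers \cite{Ke08}. Arbitrary eigenfunctions equidistribute, under suitable assumptions on $A$, along a density one set of $N$ \cite{KR01,KORS} and along powers of suitable primes \cite{BS}.

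Without such restrictions equidistribution can fail. For $g=1$, Faure, Nonnenmacher and De Bi\`evre \cite{FND} found the semiclassical measure $\frac12\delta_0+\frac12\mathrm{Leb}$, and for $g>1$ Kelmer \cite{Ke10} found semiclassical measures on proper submanifolds. In the other direction, for $g=1$ periodic orbits carry at most half of the mass \cite{FN}, and $h(\mu)\geq\frac12\htop(A)$ \cite{Br}. These results, together with the entropy bounds for geodesic flows in \cite{An,AN}, fit the following conjecture, which we state for cat maps.

\begin{conj}[Anantharaman--Koch--Nonnenmacher \cite{AKN}]
Every semiclassical measure satisfies $h(\mu)\geq\frac12\htop(A)$.
\end{conj}

If $\chi_1\geq\dots\geq\chi_g$ are the positive Lyapunov exponents, then $\htop(A)=\sum_i\chi_i$, and Rivi\`ere \cite{Ri} proved
\begin{equation}\label{e:Riviere}
h(\mu)\geq\sum_{i=1}^g\max(\chi_i-\tfrac12\chi_1,0).
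\end{equation}
The right hand side never exceeds $\frac12\htop(A)$.

\begin{rem}
There are also strong results on the support of $\mu$ \cite{DJez,Kim}. For joint eigenfunctions of irreducible higher rank actions, Rivi\`ere and Wolf \cite{RW} obtain a Lebesgue component of weight at least $\frac12$. Further work on entropy for hyperbolic surfaces is announced in \cite{CD}. We know of no earlier example of a cat map for which a bound above $\frac12\htop(A)$ was proved for all semiclassical measures.
\end{rem}

Here we show that, for suitable cat maps, the constant $\frac12$ can be replaced by any constant less than $1$.

\subsection{Results}
\begin{thm}\label{t:main}
For every $\epsilon>0$ there are $g$ and a hyperbolic $A\in\Sp(2g,\bbZ)$ such that every semiclassical measure of $A$ satisfies
\[h(\mu)\geq(1-\epsilon)\,\htop(A).\]
\end{thm}

The maps are singled out by conditions on their eigenvalues. Let $m\geq2$. We call a matrix $A\in\Sp(2g,\bbZ)$ with $A\equiv I\pmod 2$ \emph{$m$-graded} if the following hold.
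\begin{enumerate}
\item[(a)] For every $t\geq1$ the characteristic polynomial of $A^t$ is irreducible over $\bbQ$.
\item[(b)] For some $\ell>0$, the absolute values of the eigenvalues of $A$ are the numbers $e^{\pm\ell/k}$, $1\leq k\leq m+1$.
\item[(c)] If $d_k$ is the number of eigenvalues of absolute value $e^{\ell/k}$ and $h_k=d_k\ell/k$, then
\[h_k\geq10m^6(h_1+\dots+h_{k-1}),\qquad 2\leq k\leq m+1.\]
\end{enumerate}
Here $\htop(A)=h_1+\dots+h_{m+1}$, and by (c) the last term accounts for nearly all of the sum.

\begin{thm}\label{t:exist}
For every $m\geq2$ there is an $m$-graded matrix.
\end{thm}

For these matrices we bound the total weight of all ergodic components whose entropy is not close to the maximum. The bound also holds for logarithmic quasimodes.

\begin{thm}\label{t:weight}
Let $A$ be $m$-graded. Let $\psi_N\in\calH_N$ be unit vectors, along any sequence $N\to\infty$, that satisfy \eqref{e:limit} and
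\begin{equation}\label{e:quasi}
\norm{U_N(A)\psi_N-e^{i\theta_N}\psi_N}=o(1/\log N)
\end{equation}
for some real $\theta_N$. If $\mu=\int\mu_x\,d\mu(x)$ is the ergodic decomposition of $\mu$, then
\[\mu\{x: h(\mu_x)<h_{m+1}\}\leq\frac1m.\]
\end{thm}

By the variational principle this limits the strength of scars.

\begin{cor}
For $\mu$ as in Theorem \ref{t:weight}, the set of all periodic points has mass at most $1/m$. So does every closed invariant set of topological entropy less than $h_{m+1}$.
\end{cor}

\begin{rem}
For an $m$-graded matrix, \eqref{e:Riviere} gives only $h(\mu)\geq h_1/2$. Our results still fall short of quantum unique ergodicity for any fixed map. The dimension grows rapidly as $\epsilon\to0$, and the proof needs the exact ratios in (b).
\end{rem}

\subsection{Outline}
Let $\tau=\lfloor\ell^{-1}\log N\rfloor$. By (b), the $k$-th group of expanding directions reaches the Planck scale at time $k\tau$. The uncertainty principle in these directions suggests that a state cannot be strongly localized both at time $t$ and at time $t+k\tau$. For $k=1$ this is the mechanism behind the bounds on scars in \cite{BoD,FN}. Using all $k\leq m$ leaves room for localization at only one of the times $t,t+\tau,\dots,t+m\tau$.

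There are two obstacles. First, a measure with a small loss of entropy is not strongly localized in any obvious sense. We use (a) to show that it is nevertheless nearly zero dimensional along each of the first $m$ groups of directions. Second, for $k\geq2$ the time $k\tau$ lies beyond the Ehrenfest time, and there is no symbolic calculus in the faster directions. We show that these directions cost only a power of $N$, which by (c) is smaller than the gain from the $k$-th group.

Section \ref{s:BKG} collects background, and Section \ref{s:maps} proves Theorem \ref{t:exist}. The two obstacles are treated in Sections \ref{s:thin} and \ref{s:prod}. Theorems \ref{t:weight} and \ref{t:main} are deduced in Section \ref{s:back}.

\section{Background}\label{s:BKG}
We refer to \cite{BD,KR00,Ke10} for details of the quantization.

\subsection{Classical dynamics}
Points of $\bbR^{2g}$ are columns and frequencies $n=(n_1,n_2)\in\bbZ^g\times\bbZ^g$ are rows. The form $\omega(n,n')=n_1\cdot n_2'-n_2\cdot n_1'$ is preserved by $n\mapsto nA$.

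Let $A$ be $m$-graded, and let $E_k^\pm\subset\bbR^{2g}$ be the invariant subspace belonging to the eigenvalues of absolute value $e^{\pm\ell/k}$. By (a), $A$ is diagonalizable over the complex numbers. So $E_k^+$ has a basis $u_{k,1},\dots,u_{k,d_k}$ in which $A$ is $e^{\ell/k}$ times an orthogonal matrix. Since $\omega$ is invariant and nondegenerate, there are bases $s_{k,1},\dots,s_{k,d_k}$ of the $E_k^-$ with
\begin{equation}\label{e:omega}
\omega(n,n')=\sum_{k,a}\big((n\cdot u_{k,a})(n'\cdot s_{k,a})-(n\cdot s_{k,a})(n'\cdot u_{k,a})\big),
\end{equation}
and in these bases $A$ is $e^{-\ell/k}$ times an orthogonal matrix. We give $\bbR^{2g}$ the Euclidean norm for which all the $u_{k,a},s_{k,a}$ form an orthonormal basis.

\subsection{Quantum kinematics}
Write $e(x)=e^{2\pi ix}$. On $\calH_N=L^2((\bbZ/N\bbZ)^g)$ the unitary operators
\[T_N(n)\psi(y)=e\Big(\frac{n_1\cdot n_2}{2N}+\frac{n_2\cdot y}{N}\Big)\psi(y+n_1)\]
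satisfy
\begin{equation}\label{e:Weyl}
T_N(n)T_N(n')=e\Big(\frac{\omega(n,n')}{2N}\Big)T_N(n+n').
\end{equation}
One sets $\Op_N(f)=\sum_n\hat f(n)T_N(n)$. The \emph{spectrum} of a trigonometric polynomial $f$ is the support of $\hat f$. If it lies in $[-R,R]^{2g}$, then
\begin{equation}\label{e:norm}
\norm{\Op_N(f)}\leq e^{\pi gR^2/N}\norm{f}_\infty.
\end{equation}
Indeed, $\Op_N(f)$ is the anti-Wick quantization of the function $f_1$ with $\hat f_1(n)=e^{\pi n\cdot n/2N}\hat f(n)$, so its norm is at most $\norm{f_1}_\infty$ (see \cite{BD}). Expanding the exponential in a power series and applying Bernstein's inequality to each term gives \eqref{e:norm}.

\subsection{Quantum dynamics}
For $A\equiv I\pmod2$ the propagator is determined up to a phase by the exact Egorov identity
\begin{equation}\label{e:Egorov}
U_N(A)^{-1}\Op_N(f)U_N(A)=\Op_N(f\circ A).
\end{equation}

\subsection{Self-similar measures}
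We need one deep result from fractal geometry. It is the case of equal weights and no projection in \cite[Theorem 1.11]{CS}, which extends Shmerkin's theorem on the line \cite{Sh}.

\begin{thmCS}[Corso--Shmerkin]
Let $0<\lambda<1$. Let $O$ be an orthogonal map of $\bbR^d$ with distinct complex eigenvalues, such that the closed group it generates is connected. Let $(t_v)_{v\in\calD}$ be a finite family in $\bbR^d$. Assume there is $c>0$ such that, for every $k\geq1$ and all distinct words $(v_i),(v_i')\in\calD^k$, the projection of
\[\sum_{i=0}^{k-1}(\lambda O)^i(t_{v_i}-t_{v'_i})\]
to each minimal nonzero $O$-invariant subspace has length at least $c^k$. Let $\varrho$ be the law of $\sum_{i\geq0}(\lambda O)^it_{v_i}$, with the $v_i$ independent and uniform in $\calD$. Then for every $q>1$ the $L^q$ dimension of $\varrho$ is $\min(s,d)$, where $s=\log|\calD|/\log(1/\lambda)$.
\end{thmCS}

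Suppose that $s\leq d$. The conclusion gives $\sum_Q\varrho(Q)^q\leq R^{(q-1)s-o(1)}$, the sum being over dyadic cubes of side $R\to0$. As $q$ is arbitrary, every ball of radius $R$ has mass at most $R^{s-o(1)}$. Each word of length $k$ puts mass $|\calD|^{-k}=\lambda^{ks}$ within distance $O(\lambda^k)$ of its partial sum. Hence
\begin{equation}\label{e:CS}
\sup_{y\in\bbR^d}\#\Big\{(v_i)\in\calD^k:\Big|\sum_{i=0}^{k-1}(\lambda O)^it_{v_i}-y\Big|\leq\lambda^k\Big\}=e^{o(k)}.
\end{equation}

\subsection{Notation}
The Fourier transform on $\bbR^d$ is $\calF u(y)=\hat u(y)=\int u(x)e(-x\cdot y)\,dx$. Balls are closed, and $X\ll Y$ means $X=O(Y)$.

\section{Construction of the Maps}\label{s:maps}
The eigenvalues will be monomials in the conjugates of a Salem number.

\begin{proof}[\bf Proof of Theorem \ref{t:exist}]
Put $r_k=2k(20m^6)^{k-1}$ and $r=r_1+\dots+r_{m+1}$, an even number. Take a totally real field $K_0$ of degree $r$, and let $K=K_0(\sqrt\delta)$, where $\delta\in K_0$ is positive at exactly one real place. The unit ranks of $K$ and $K_0$ are $r$ and $r-1$. So $K$ has a unit $\alpha$ of infinite order and relative norm $1$. After replacing $\alpha$ by its square, its images under the $2r$ embeddings of $K$ are
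\[\alpha_1^{\pm1},\dots,\alpha_r^{\pm1},\qquad\alpha_1>1,\quad|\alpha_2|=\dots=|\alpha_r|=1.\]
The value $\alpha_1$ occurs only once, so these $2r$ numbers are distinct. The Galois group $G$ of the field they generate permutes them transitively.

We note two standard facts. First, the $\alpha_i$ are multiplicatively independent. Indeed, given a relation, apply an element of $G$ sending $\alpha_i$ to $\alpha_1$ and take absolute values. This shows that the $i$-th exponent vanishes. Second, some element of $G$ inverts every $\alpha_i$. Complex conjugation fixes $\alpha_1$ and inverts the others, so for each $i$ one of its conjugates in $G$ fixes $\alpha_i$ and inverts the others. The product of these $r$ elements inverts each $\alpha_i$, because $r-1$ is odd.

Let $\beta=\prod_i\alpha_i^{a_i}$, where for each $k\leq m+1$ exactly $r_k$ of the exponents $a_i$ equal $(m+1)!/k$. For $\sigma\in G$ there is exactly one pair $(i,\pm)$ with $\sigma\alpha_i=\alpha_1^{\pm1}$, and then $|\sigma\beta|=\alpha_1^{\pm a_i}$. By transitivity all $2r$ pairs occur equally often. Put $\ell_0=(m+1)!\log\alpha_1$. It follows that, for each $k$ and each sign, a proportion $r_k/2r$ of the conjugates of $\beta$ have absolute value $e^{\pm\ell_0/k}$. All the conjugates lie in the torsion free group generated by the $\alpha_i$, so distinct conjugates have distinct $t$-th powers for every $t\geq1$.

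Since $\beta^{-1}\neq\beta$ is a conjugate of $\beta$, the degree of $\beta$ is twice the degree $g$ of $\gamma=\beta+\beta^{-1}$. Let $q$ be the minimal polynomial of $\gamma$. The trace dual of $\bbZ[\gamma]$ is $q'(\gamma)^{-1}\bbZ[\gamma]$, so
\[\big((x,y),(x',y')\big)\mapsto\operatorname{Tr}_{\bbQ(\gamma)/\bbQ}\frac{xy'-x'y}{q'(\gamma)}\]
is a unimodular alternating form on $\bbZ[\gamma]^2$. It is preserved by $\left(\begin{smallmatrix}0&-1\\1&\gamma\end{smallmatrix}\right)$. In a symplectic basis this map is a matrix $A_0\in\Sp(2g,\bbZ)$ whose eigenvalues are the conjugates of $\beta$.

Take a positive power $A=A_0^t\equiv I\pmod2$. It satisfies (a), and (b) with $\ell=t\ell_0$. Also $h_k$ is proportional to $r_k/k$, so $h_k=20m^6h_{k-1}$, and (c) follows.
\end{proof}

\section{Analysis of Low Entropy Measures}\label{s:thin}
From now on $A$ is a fixed $m$-graded matrix. For an integer $L\geq1$ put $\Lambda_j=e^{\ell L/j}$. We call $\Omega\subset\bbT^{2g}$ \emph{$L$-thin} if, for all $1\leq j\leq m$ and $z\in\bbT^{2g}$,
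\begin{enumerate}
\item[(i)] $\{x\in E_j^+:|x|\leq1,\ z+x\in\Omega\}$ is covered by at most $\Lambda_j^{1/8}$ balls of radius $\Lambda_j^{-1}$;
\item[(ii)] $\{y\in E_j^-:|y|\leq\Lambda_j,\ z+y\in\Omega\}$ is covered by at most $\Lambda_j^{1/8}$ balls of radius $1$.
\end{enumerate}

\begin{prop}\label{p:thin}
Let $\nu$ be an invariant probability measure, almost all of whose ergodic components have entropy less than $h_{m+1}$. Let $\eta>0$. For every sufficiently large $L$ there is an open $L$-thin set $\Omega$ with $\nu(\Omega)\geq1-2\eta$.
\end{prop}

Bounding slices through $L^q$ dimensions is an idea of Shmerkin \cite{Sh}, and Jordan and Rapaport \cite{JR} applied his theorem to general ergodic measures on the line. We adapt these ideas to the torus.

For $x\in\bbT^{2g}$ let $x_t\in[0,1)^{2g}$ represent $A^tx$. The \emph{digits} $c_t(x)=Ax_{t-1}-x_t$ lie in a finite set $\calC\subset\bbZ^{2g}$. They satisfy $c_t(x)=c_1(A^{t-1}x)$ and
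\begin{equation}\label{e:Z}
Z_L(x):=\sum_{t=1}^LA^{-t}c_t(x)=x_0-A^{-L}x_L.
\end{equation}
Let $\pi$ be the orthogonal projection onto $E_{m+1}^+$. On this space $A^{-1}=\lambda O$, with $\lambda=e^{-\ell/(m+1)}$ and $O$ orthogonal. Let $p_0$ be the number of components of the closed group generated by $O$.

\begin{lem}\label{l:collide}
There is an integer $r$, depending only on $A$, with the following property. Let $p>2r$ be a multiple of $p_0$. Let $\calD$ be a nonempty set of at most $e^{ph_{m+1}}$ vectors of the form $\sum_{r<t\leq p-r}A^{-t}c_t$ with $c_t\in\calC$. Then, as $k\to\infty$,
\[\sup_y\#\Big\{(v_i)\in\calD^k:\Big|\pi\sum_{i=0}^{k-1}A^{-ip}v_i-y\Big|\leq\lambda^{kp}\Big\}=e^{o(k)}.\]
\end{lem}
\begin{proof}
For two distinct words consider the integer vector
\[V=\sum_{i=0}^{k-1}A^{-ip}(v_i-v'_i).\]
We claim that $V\neq0$. After removing a common initial segment we may assume $v_0\neq v_0'$. If $V=0$, then
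\[A^p(v_0-v_0')=-\sum_{i\geq1}A^{-(i-1)p}(v_i-v_i').\]
The left side is a sum of bounded vectors multiplied by distinct powers $A^t$ with $t\geq r$, so its stable component is $O(\lambda^r)$. The right side is such a sum with $t<-r$, so its unstable component is $O(\lambda^r)$. For large $r$ this is impossible for a nonzero integer vector. This proves the claim.

By (a) we can choose a basis of left eigenvectors $\phi_1,\dots,\phi_{2g}$ of $A$ that have algebraic integer entries and form a single Galois orbit. The numbers $\phi_iV$ are not all zero and are conjugate, so their product is a nonzero integer. Since $|V|\ll e^{\ell kp}$, each of them satisfies
\[|\phi_iV|\gg|V|^{1-2g}\gg e^{-2g\ell kp}.\]
This verifies the separation hypothesis of the Corso--Shmerkin theorem on $E^+_{m+1}$, for the linear part $\lambda^pO^p$ and the translations $t_v=\pi v$. The eigenvalues of $O^p$ are distinct by (a). The closed group generated by $O^p$ is connected because $p_0\mid p$. Finally, $|\calD|\leq e^{ph_{m+1}}=\lambda^{-pd_{m+1}}$ says that $s\leq d_{m+1}$. So \eqref{e:CS} applies.
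\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:thin}]
We may assume $\eta<1$. Fix a small $\gamma>0$. Implied constants in this proof depend only on $A$.

Let $\calW$ be the set of words in $\calC^p$ that occur as $(c_1(x),\dots,c_p(x))$ with $\nu$-probability at least $e^{-ph_{m+1}}$. Then $|\calW|\leq e^{ph_{m+1}}$. By the Shannon--McMillan--Breiman theorem for invariant measures, the total probability of $\calW$ tends to $1$ as $p\to\infty$. Fix a multiple $p$ of $p_0$ for which this probability is at least $1-\gamma\eta$ and $\gamma p\geq2r+1$. Let
\[\calD=\Big\{\sum_{r<t\leq p-r}A^{-t}c_t:(c_1,\dots,c_p)\in\calW\Big\}.\]

For large $L$ put $k=\lfloor L/p\rfloor$, and cut the first $kp$ digits of $x$ into $k$ blocks of length $p$. A block is \emph{bad} if it is not in $\calW$. Let $\Omega_0$ be the set of $x$ with at most $\gamma k$ bad blocks. By invariance and Markov's inequality, $\nu(\Omega_0)\geq1-\eta$.

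Call a position $t\leq L$ exceptional if it lies in a bad block, or is among the first $r$ or last $r$ positions of a block, or exceeds $kp$. For $x\in\Omega_0$ there are at most $3\gamma L$ such positions. So there are at most $2^k|\calC|^{3\gamma L}=e^{O(\gamma L)}$ choices for the set of bad blocks and the exceptional digits. Once these are fixed,
\[Z_L(x)=Z'+\sum_{i=0}^{k-1}A^{-ip}v_i,\qquad v_i\in\calD,\]
with $Z'$ fixed. (In a bad block we take $v_i$ to be a fixed element of $\calD$ and adjust $Z'$.) Lemma \ref{l:collide} now shows the following, for large $L$:
\begin{equation}\label{e:count}
\#\{Z_L(x):x\in\Omega_0,\ \pi Z_L(x)=y+O(\lambda^L)\}\leq e^{O(\gamma L)}
\end{equation}
uniformly in $y$.

Let $\Omega^+$ be the open $e^{-\ell L}$-neighborhood of $\Omega_0$. Let $z\in[0,1)^{2g}$ and $j\leq m$, and suppose that $z+x\in\Omega^+$ with $x\in E_j^+$, $|x|\leq1$. Then there are $x'\in\Omega_0$ and $v\in\bbZ^{2g}$ with $|v|\ll1$ such that
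\[x'_0=z+x+v+O(e^{-\ell L}).\]
Since $\pi x=0$, \eqref{e:Z} gives $\pi Z_L(x')=\pi(z+v)+O(\lambda^L)$. By \eqref{e:count}, the pair $(v,Z_L(x'))$ takes at most $e^{O(\gamma L)}$ values for the given $z$. Projecting \eqref{e:Z} to $E_j^+$ shows that this pair determines $x$ up to $O(\Lambda_j^{-1})$. If $\gamma$ was chosen small enough in terms of $A$, it follows that $\Omega^+$ satisfies (i) for all large $L$.

The same argument for $A^{-1}$ gives an open set $\Omega^-$ with $\nu(\Omega^-)\geq1-\eta$ that satisfies (i) with $E_j^-$ in place of $E_j^+$. On $E_j^-$ the map $A^L$ is a similarity of ratio $\Lambda_j^{-1}$, so $A^{-L}\Omega^-$ satisfies (ii). Take $\Omega=\Omega^+\cap A^{-L}\Omega^-$.
\end{proof}

\section{Estimates for Products of Observables}\label{s:prod}

\subsection{An uncertainty principle}
The next lemma gives a gain for every scale at which two sets are thin, and no loss at the other scales. It is a continuous relative of the submultiplicativity found by Dyatlov and Jin \cite{DJin} for discrete Cantor sets.

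\begin{lem}\label{l:FUP}
Let $\Lambda\geq2$ and $K\geq1$, let $S\subset\bbZ$ be finite, and let $X,Y\subset\bbR^d$ be Borel sets. Assume that for every $b\in S$
\begin{itemize}
\item the part of $X$ in any ball of radius $\Lambda^{-b}$ is covered by at most $K$ balls of radius $\Lambda^{-b-1}$;
\item the part of $Y$ in any ball of radius $\Lambda^{b+1}$ is covered by at most $K$ balls of radius $\Lambda^{b}$.
\end{itemize}
Then $\norm{1_Y\calF1_X}_{L^2\to L^2}\leq(CK\Lambda^{-d/2})^{|S|}$, where $C$ depends only on $d$.
\end{lem}
\begin{proof}
Implied constants here depend only on $d$. Assume $Y\neq\emptyset$ and let $u\in L^2$ vanish off $X$. Put $\rho=|\hat u|^2$ and
\[w_b(y)=(1+\Lambda^{-b}\dist(y,Y))^{-d-1},\qquad I_b=\int\rho\,w_b.\]
The numbers $I_b$ are nondecreasing in $b$ and lie between $\int_Y\rho$ and $\norm u^2$. So it suffices to show that $I_b\ll K^2\Lambda^{-d}I_{b+1}$ for $b\in S$. After a dilation we may take $b=0$.

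Fix a smooth $\chi\geq0$ supported in the unit ball, with $\int\chi=1$. Let $\Phi=|\hat\chi|^2$ and $\Phi_\Lambda=\Lambda^{-d}\Phi(\cdot/\Lambda)$. Suppose that $v\in L^2$ is supported in at most $K$ balls of radius $\Lambda^{-1}$. The convolution of $v(x)e(-x\cdot y)$ with $\Lambda^d\chi(\Lambda x)$ has integral $\hat v(y)$, and its support has measure $O(K\Lambda^{-d})$. By Cauchy--Schwarz and Plancherel,
\[|\hat v|^2\ll K\,|\hat v|^2*\Phi_\Lambda.\]
Apply this to $v_x=u\,\chi(\cdot-x)$ and integrate over $x$. Since $\int|\hat v_x|^2dx=\rho*\Phi$, we get the pointwise bound
\begin{equation}\label{e:smooth}
\rho*\Phi\ll K\,\rho*\Phi*\Phi_\Lambda.
\end{equation}

Next, the average of $w_0$ over the ball $B(y,\Lambda)$ is $O(K\Lambda^{-d}w_1(y))$. If $\dist(y,Y)\geq2\Lambda$, this holds because $w_0\ll\Lambda^{-d-1}w_1(y)$ on the whole ball. Otherwise $w_1(y)\gg1$, and on the ball the distance to $Y$ equals the distance to $Y\cap B(y,4\Lambda)$. The latter set is covered by $O(K)$ unit balls, so the integral of $w_0$ over $B(y,\Lambda)$ is $O(K)$, as required.

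The weights satisfy $w_b(y+y')\leq(1+\Lambda^{-b}|y'|)^{d+1}w_b(y)$, and $\Phi$ is even and rapidly decreasing. Therefore
\[w_0\ll w_0*\Phi\ll w_0,\qquad w_0*\Phi_\Lambda\ll K\Lambda^{-d}w_1.\]
Integrating \eqref{e:smooth} against $w_0$ gives
\[I_0\ll\int(\rho*\Phi)w_0\ll K\int\rho\,(w_0*\Phi*\Phi_\Lambda)\ll K^2\Lambda^{-d}I_1.\qedhere\]
\end{proof}

\subsection{Changing the commutation relations}
Let $B$ be a real bilinear form on $\bbZ^D$. A \emph{$B$-system} is a family of unitary operators $W(n)$, $n\in\bbZ^D$, on a nonzero Hilbert space, with
\[W(n)W(n')=e(B(n,n'))W(n+n').\]
An example is $V_B(n)\delta_{n'}=e(B(n,n'))\delta_{n+n'}$ on $\ell^2(\bbZ^D)$. For a trigonometric polynomial $f$ on $\bbT^D$ put
\[V_B(f)=\sum_n\hat f(n)V_B(n),\qquad\norm f_B=\norm{V_B(f)}.\]
The following is a form of Fell's absorption principle.

\begin{lem}\label{l:Fell}
For every $B$-system $W$,
\[\norm f_B=\sup_{z\in\bbT^D}\Big\Vert\sum_n\hat f(n)e(n\cdot z)W(n)\Big\Vert.\]
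In particular, translating $f$ does not change $\norm f_B$.
\end{lem}
\begin{proof}
The unitary map $\delta_{n'}\otimes\psi\mapsto\delta_{n'}\otimes W(n')\psi$ conjugates $V_B(n)\otimes I$ to $V_0(n)\otimes W(n)$. Passing to Fourier series in the first factor turns $V_0(n)$ into multiplication by $e(n\cdot z)$.
\end{proof}

The next lemma bounds the cost of changing $B$ by a form of rank one. The change is not assumed to be small.

\begin{lem}\label{l:rank}
Let $B'(n,n')=B(n,n')+l(n)l'(n')$ with real linear forms $l,l'$. If $|l|\leq R$ and $|l'|\leq R'$ on the spectrum of $f$, with $R>0$, then
\[\norm f_{B'}\leq e^{2\pi}(2RR'+3)^{1/2}\norm f_B.\]
\end{lem}
\begin{proof}
Consider $\Psi(t)=\sum_n\hat f(n)e(tl(n)/R)V_B(n)$. It has exponential type at most $2\pi$, and $\norm{\Psi(t)}=\norm f_B$ for real $t$ by Lemma \ref{l:Fell}. Bernstein's inequality, applied to its matrix coefficients, gives $\norm{\Psi^{(q)}(t)}\leq(2\pi)^q\norm f_B$.

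For $k\in\bbZ$ let $\Pi_k$ be the projection onto the span of the $\delta_{n'}$ with $k\leq Rl'(n')<k+1$. Let $J$ multiply $\delta_{n'}$ by the fractional part of $Rl'(n')$. Since $V_{B'}(f)\delta_{n'}=\Psi(Rl'(n'))\delta_{n'}$, Taylor's formula gives
\[V_{B'}(f)\Pi_k=\sum_{q\geq0}\frac{\Psi^{(q)}(k)}{q!}J^q\Pi_k.\]
Hence $\norm{V_{B'}(f)\Pi_k}\leq e^{2\pi}\norm f_B$. Moreover $\Pi_{k'}V_{B'}(f)\Pi_k=0$ unless $|k-k'|\leq RR'+1$. By Cauchy--Schwarz,
\[\norm{V_{B'}(f)u}^2\leq(2RR'+3)\sum_k\norm{V_{B'}(f)\Pi_ku}^2,\]
and the lemma follows.
\end{proof}

\subsection{Products beyond the Ehrenfest time}
Let $\Omega$ be an open $L$-thin set, and let $F$ be a trigonometric polynomial with
\begin{equation}\label{e:F}
0\leq F\leq1,\qquad F\leq\epsilon_L:=e^{-L\htop(A)}\ \text{ outside }\Omega.
\end{equation}
Both are fixed as $N\to\infty$, and implied constants may now depend on $A$, $L$ and $F$. Put
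\[\tau=\lfloor\ell^{-1}\log N\rfloor,\qquad M=\lfloor\tau/4L\rfloor.\]
For $S\subset\{0,\dots,M-1\}$ and $0\leq i\leq m$ define
\[F_S=\prod_{b\in S}F\circ A^{bL}\prod_{\substack{0\leq b<M\\b\notin S}}(1-F\circ A^{bL}),\qquad P_i(S)=\Op_N(F_S\circ A^{i\tau}).\]
A frequency of $F_S\circ A^{i\tau}$ has the form $n=\sum_{b<M}n^{(b)}A^{bL+i\tau}$ with $n^{(b)}=O(1)$. Summing geometric series, we find
\begin{equation}\label{e:spec}
|n\cdot u_{k,a}|\ll N^{(i+1/4)/k},\qquad|n\cdot s_{k,a}|\ll N^{-i/k}.
\end{equation}
In particular the frequencies of $F_S$ are $O(N^{1/4})$. By \eqref{e:norm} and \eqref{e:Egorov}, $\norm{P_i(S)}\leq1+O(N^{-1/2})$.

\begin{prop}\label{p:prod}
Let $L$ be sufficiently large in terms of $A$, and put $\kappa=1/(80m^3)$. If $1\leq j\leq m$ and $|S_0\cap S_j|\geq M/m^3$, then
\[\norm{P_0(S_0)P_1(S_1)\cdots P_j(S_j)}\ll N^{-\kappa},\]
uniformly in $S_0,\dots,S_j$.
\end{prop}
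\begin{proof}
For $\bn=(n_0,\dots,n_j)\in(\bbZ^{2g})^{j+1}$ let $W(\bn)=T_N(n_0)\cdots T_N(n_j)$. By \eqref{e:Weyl} this is a $B$-system for
\[B(\bn,\bn')=\frac1N\sum_{i>i'}\omega(n_i,n'_{i'})+\frac1{2N}\sum_i\omega(n_i,n'_i).\]
The product to be estimated is $\sum\hat f(\bn)W(\bn)$, where
\[f(x_0,\dots,x_j)=\prod_{i=0}^jF_{S_i}(A^{i\tau}x_i).\]
By Lemma \ref{l:Fell} its norm is at most $\norm f_B$.

\emph{Step 1: simplifying the form.} Insert \eqref{e:omega} into $B$. This writes $B$ as a sum of $O(1)$ forms of rank one. Up to factors $\pm1$ or $\pm\frac12$ they are
\[N^{-1}(n_i\cdot u_{k,a})(n'_{i'}\cdot s_{k,a})\quad\text{and}\quad N^{-1}(n_i\cdot s_{k,a})(n'_{i'}\cdot u_{k,a}),\qquad i\geq i'.\]
We bound the quantity $RR'$ of Lemma \ref{l:rank} by \eqref{e:spec}. For forms of the second kind $RR'\ll1$. For those of the first kind
\[RR'\ll N^{(i-i'+1/4)/k-1},\]
which is $O(1)$ unless $k\leq i-i'$. So only terms with $k\leq j$ can be large. For $k=j$ this requires $(i,i')=(j,0)$, and we keep these terms:
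\[B_0(\bn,\bn')=\frac1N\sum_{a=1}^{d_j}(n_j\cdot u_{j,a})(n_0'\cdot s_{j,a}).\]
For each $k<j$ there are at most $j^2d_k$ large terms, and each has $RR'\ll N^{j/k}$. Remove the terms of $B-B_0$ one at a time with Lemma \ref{l:rank}. The total cost is a constant times $N$ to the power
\[\frac{j^3}2\sum_{k<j}\frac{d_k}k\leq\frac{m^3}2\cdot\frac{d_j}{10m^6j},\]
where we used (c). Thus
\begin{equation}\label{e:cost}
\norm f_B\ll N^{d_j/(20m^3j)}\norm f_{B_0}.
\end{equation}

\emph{Step 2: applying the uncertainty principle.} Write $d=d_j$ and $\Lambda=\Lambda_j$. To $\bn$ attach the vectors $\xi=N^{-1}(n_j\cdot u_{j,a})_a$ and $p=(n_0\cdot s_{j,a})_a$ in $\bbR^d$. The operators
\[W_0(\bn)v(x)=e(\xi\cdot(x-p))\,v(x-p)\]
on $L^2(\bbR^d)$ form a $B_0$-system. For $z=(z_0,\dots,z_j)$ we have
\[\sum_\bn\hat f(\bn)e(\bn\cdot z)W_0(\bn)=c\,\calF^{-1}\phi_0\,\calF\phi_j.\]
Here $c=\prod_{0<i<j}F_{S_i}(A^{i\tau}z_i)\in[0,1]$, and $\phi_0,\phi_j$ denote multiplication by
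\[\phi_0(y)=F_{S_0}\Big(z_0-\sum_ay_as_{j,a}\Big),\quad\phi_j(x)=F_{S_j}\Big(A^{j\tau}\Big(z_j+\frac1N\sum_ax_au_{j,a}\Big)\Big).\]
So $\norm f_{B_0}\leq\sup_z\norm{\phi_0\calF\phi_j}$ by Lemma \ref{l:Fell}.

For $b\in S:=S_0\cap S_j$ define
\begin{align*}
Y_b&=\Big\{y:A^{bL}\Big(z_0-\sum_ay_as_{j,a}\Big)\in\Omega\Big\},\\
X_b&=\Big\{x:A^{bL+j\tau}\Big(z_j+\frac1N\sum_ax_au_{j,a}\Big)\in\Omega\Big\}.
\end{align*}
On $E_j^-$ the map $A^{bL}$ is a similarity of ratio $\Lambda^{-b}$. On $E_j^+$ the map $N^{-1}A^{bL+j\tau}$ is a similarity of ratio $\Lambda^be^{\ell\tau}/N$, and $e^{-\ell}<e^{\ell\tau}/N\leq1$. This is where the exact ratios in (b) are used. Since $\Omega$ is $L$-thin, $X_b$ and $Y_b$ satisfy the hypotheses of Lemma \ref{l:FUP} at the scale $b$, with $K=C_1\Lambda^{1/8}$ and $C_1$ depending only on $A$.

By \eqref{e:F},
\[0\leq\phi_0\leq\prod_{b\in S}(1_{Y_b}+\epsilon_L),\qquad0\leq\phi_j\leq\prod_{b\in S}(1_{X_b}+\epsilon_L).\]
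Replacing $\phi_0,\phi_j$ by these majorants can only increase the norm. Expand both products. For $S',S''\subset S$, apply Lemma \ref{l:FUP} to $Y=\bigcap_{b\in S'}Y_b$ and $X=\bigcap_{b\in S''}X_b$, with the scales in $S'\cap S''$. With $\sigma=CC_1\Lambda^{1/8-d/2}$ this gives
\[\norm{\phi_0\calF\phi_j}\leq\sum_{S',S''\subset S}\epsilon_L^{|S\setminus S'|+|S\setminus S''|}\sigma^{|S'\cap S''|}=(\sigma+2\epsilon_L+\epsilon_L^2)^{|S|}.\]
Now $\epsilon_L\leq\Lambda^{-d}$, and $CC_1$ does not depend on $L$. So for large $L$ the expression in parentheses is at most $\Lambda^{-d/4}$. Since $|S|\geq M/m^3$ and $\Lambda^M\gg N^{1/(4j)}$, we obtain
\[\norm f_{B_0}\ll N^{-d_j/(16m^3j)}.\]
Together with \eqref{e:cost} this gives $\norm f_B\ll N^{-d_j/(80m^3j)}$. Finally, $d_j/j\geq d_1\geq1$ by (c).
\end{proof}

\section{Back to Semiclassical Measures}\label{s:back}
It remains to turn Proposition \ref{p:prod} into a bound for a single matrix element. The operators $P_i(S)$ for different $i$ need not even approximately commute, so they cannot be treated as events in a probability space. We use a generating polynomial instead.

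\begin{prop}\label{p:mass}
Let $\mu$ be as in Theorem \ref{t:weight}, and let $L$ be sufficiently large in terms of $A$. Then $\mu(\Omega)\leq1/m$ for every open $L$-thin set $\Omega$.
\end{prop}
\begin{proof}
It suffices to prove $\int F\,d\mu\leq1/m$ for every $F$ as in \eqref{e:F}. Indeed, the Fej\'er means of a continuous function $\bbT^{2g}\to[0,1]$ supported in $\Omega$ converge to it uniformly, and so eventually satisfy \eqref{e:F}. Besides the requirement of Proposition \ref{p:prod}, we take $L$ so large that $(m+1)\log2\leq2\kappa\ell L$. Then
\begin{equation}\label{e:patterns}
2^{(m+1)M}\leq N^{\kappa/2}.
\end{equation}

For complex $\zeta$ let
\[H_\zeta=\prod_{b=0}^{M-1}\big(1+(\zeta-1)F\circ A^{bL}\big)=\sum_S\zeta^{|S|}F_S,\]
and define the polynomial
\[G(\zeta)=\big\langle\Op_N(H_\zeta)\Op_N(H_\zeta\circ A^\tau)\cdots\Op_N(H_\zeta\circ A^{m\tau})\psi_N,\psi_N\big\rangle.\]
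For $|\zeta|\leq1$ each factor of $H_\zeta$ is a convex combination of $1$ and $\zeta$, so $|H_\zeta|\leq1$. The frequencies of $H_\zeta$ are $O(N^{1/4})$. By \eqref{e:norm} and \eqref{e:Egorov},
\begin{equation}\label{e:sup}
\sup_{|\zeta|\leq1}|G(\zeta)|\leq1+o(1).
\end{equation}
Since $H_1=1$,
\[G'(1)=\sum_{i=0}^m\sum_{b=0}^{M-1}\langle\Op_N(F\circ A^{bL+i\tau})\psi_N,\psi_N\rangle.\]
All the times $bL+i\tau$ are $O(\log N)$. So \eqref{e:Egorov}, \eqref{e:quasi} and \eqref{e:limit} give
\begin{equation}\label{e:der}
G'(1)=(m+1)M\Big(\int F\,d\mu+o(1)\Big).
\end{equation}

Now expand
\[G(\zeta)=\sum_{S_0,\dots,S_m}\zeta^{|S_0|+\dots+|S_m|}\langle P_0(S_0)\cdots P_m(S_m)\psi_N,\psi_N\rangle.\]
If $|S_i\cap S_{i'}|<M/m^3$ for all $i<i'$, then
\[\sum_i|S_i|\leq\Big|\bigcup_iS_i\Big|+\sum_{i<i'}|S_i\cap S_{i'}|\leq\Big(1+\frac1m\Big)M.\]
So every term of larger degree has $|S_i\cap S_{i'}|\geq M/m^3$ for some $i<i'$. By \eqref{e:Egorov}, the partial product $P_i(S_i)\cdots P_{i'}(S_{i'})$ is unitarily conjugate to a product as in Proposition \ref{p:prod}, with $j=i'-i$. The other factors have norm $O(1)$. The coefficient of such a term is therefore $O(N^{-\kappa})$. By \eqref{e:patterns}, the absolute values of all these coefficients add up to $O(N^{-\kappa/2})$.

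Delete these terms, whose degrees are $O(\log N)$. We are left with a polynomial $G_0$ of degree at most $(1+1/m)M$ that still satisfies \eqref{e:sup} and \eqref{e:der}. Bernstein's inequality $|G_0'(1)|\leq\deg G_0\cdot\sup_{|\zeta|\leq1}|G_0(\zeta)|$ gives
\[(m+1)M\Big(\int F\,d\mu+o(1)\Big)\leq\Big(1+\frac1m\Big)M\,(1+o(1)).\]
Dividing by $(m+1)M$ and letting $N\to\infty$ gives $\int F\,d\mu\leq1/m$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:weight}]
Let $w$ be the mass of the invariant set $\{x:h(\mu_x)<h_{m+1}\}$. If $w>0$, let $\nu$ be the normalized restriction of $\mu$ to this set. Given $\eta>0$, take $L$ large enough for both Propositions \ref{p:thin} and \ref{p:mass}. They give an open $L$-thin set $\Omega$ with
\[w(1-2\eta)\leq w\,\nu(\Omega)\leq\mu(\Omega)\leq\frac1m.\]
Now let $\eta\to0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
Take $m\geq\max(2,2/\epsilon)$ and, by Theorem \ref{t:exist}, an $m$-graded matrix $A$. Eigenfunctions satisfy \eqref{e:quasi}, so Theorem \ref{t:weight} applies to every semiclassical measure $\mu$. Using (c) with $k=m+1$, we conclude that
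\[h(\mu)=\int h(\mu_x)\,d\mu(x)\geq\Big(1-\frac1m\Big)h_{m+1}\geq\Big(1-\frac2m\Big)\htop(A).\qedhere\]
\end{proof}

\end{document}
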